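\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cdim}{codim}
\DeclareMathOperator{\KL}{KL}

\title{A nearly cubic bound for off-diagonal Ramsey numbers\\ of vector spaces over $\F_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if $n\ge Cd^3(\log 2d)^C$, where $C$ is an absolute constant, then every red-blue coloring of the nonzero vectors of $\F_2^n$ has a red $d$-dimensional subspace or a blue $2$-dimensional subspace. Hunter and Pohoata proved this for $n\ge Cd^7$.

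The result comes from a new estimate for Green's sumset problem: if $A\subset\F_2^n$ has density $\alpha$, then $A+A$ contains a subspace of dimension $n/\log^{2+o(1)}(1/\alpha)$. The main tool is a small-set expansion inequality for Cayley graphs over $\F_2^n$, which we prove by iterating an entropy inequality adapted from work of Polcyn, Reiher and Schoen. The same tool improves the known bounds in Bogolyubov's lemma over $\F_2$.
\end{abstract}

\section{Introduction}

Identify the one-dimensional subspaces of $\F_2^n$ with the nonzero vectors. The Ramsey number $R_{\F_2}(s,d)$ is the least $n$ for which every red-blue coloring of these vectors admits an $s$-dimensional subspace with all nonzero vectors blue, or a $d$-dimensional subspace with all nonzero vectors red. It is finite by a theorem of Graham, Leeb and Rothschild \cite{GLR}.

The case $s=2$ arose in work of Nelson and Nomoto \cite{NN} on binary matroids. They proved that, for any even-plane matroid $N$, the $N$-free, claw-free matroids are $\chi$-bounded by the function $R_{\F_2}(2,d+1)+d(\dim N+4)$, and that $R_{\F_2}(2,d)\le (d+1)2^d$. Frederickson and Yepremyan \cite{FY} lowered the base of the exponential. Hunter and Pohoata \cite{HP} then obtained the first polynomial bound, $R_{\F_2}(2,d)=O(d^7)$, using the method of Kelley and Meka \cite{KM} as refined by Bloom and Sisask \cite{BS}. They conjectured that the true order is linear.

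The additive tools behind this bound have since been sharpened. In his work on three-term progressions, Raghavan \cite[Section 3]{Rag} reduced the codimension of the Kelley--Meka density increment to $O(\log^4(2/\alpha))$. Although this is not recorded there, his argument can be inserted into \cite{HP} to give $O(d^5)$, and we know of no better bound. Our main result is the following. Throughout the paper, $B$ denotes the constant $409$, which we have not tried to optimize.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all integers $d\ge1$,
\[R_{\F_2}(2,d)\le Cd^3(\log 2d)^B.\]
\end{theorem}

In particular, each of the matroid classes above is $\chi$-bounded by a function of the form $d^{3+o(1)}$.

As in \cite{NN,HP}, the proof goes through a question of Green \cite{Green}, who asked how large a subspace must lie in $A+A$ when $A\subset\F_2^n$ has density $\alpha$. Write $\LL(\alpha)=\max\{1,\lceil\log_2(1/\alpha)\rceil\}$. Sanders \cite{SanHalf} found a subspace of dimension $\Omega(\alpha n)$, and Hunter and Pohoata found one of dimension $\Omega((n/\LL(\alpha)^5)^{1/2})-1$. The next bound is both linear in $n$ and polylogarithmic in $1/\alpha$.

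\begin{theorem}\label{sumset}
There is an absolute constant $c>0$ such that, if $A\subset\F_2^n$ has density $\alpha>0$, then $A+A$ contains a subspace of dimension
\[\left\lfloor\frac{cn}{\LL(\alpha)^2\log^B(2\LL(\alpha))}\right\rfloor.\]
\end{theorem}

The improvement carries over to more colors. Let $R^{(r)}_{\F_2}(2;d)$ be the least $n$ such that every $r$-coloring of the nonzero vectors of $\F_2^n$ has a $2$-dimensional subspace in one of the first $r-1$ colors or a $d$-dimensional subspace in the last. The bound in \cite{HP} is $O(r(\log r+d)^7)$.

\begin{theorem}\label{multi}
There is an absolute constant $C$ such that, for all $r\ge2$ and $d\ge1$,
\[R^{(r)}_{\F_2}(2;d)\le Cr\ell^3(\log 2\ell)^B,\qquad\text{where }\ell=d+\lceil\log_2r\rceil.\]
\end{theorem}

Section \ref{overview} gives the reduction to sumsets and states the expansion inequality on which everything rests. We prove that inequality in Section \ref{expansion} and deduce Theorem \ref{multi} in Section \ref{multisec}. Section \ref{another} treats Bogolyubov's lemma.

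\bigskip

{\bf Notational conventions}. Logarithms are natural unless a base is shown. Both $f\ll g$ and $f=O(g)$ mean that $f\le Cg$ for an absolute constant $C$. The letter $G$ denotes a finite vector space over $\F_2$, and $V\le G$ means that $V$ is a subspace. For $A,X\subset G$ we put $\mu(A)=|A|/|G|$ and $\mu_X(A)=|A\cap X|/|X|$, while $\mu_A$ is the function $1_A/\mu(A)$. Inner products, norms and Fourier coefficients use the uniform probability measure, and $f*g(x)=\E_yf(y)g(x+y)$. We write $\tau_tf(x)=f(x+t)$.

A $G$-valued random variable $X$ has density $p_X(x)=|G|\,\mathbb P(X=x)$ and Shannon entropy $H(X)$. Summands in a sum of random variables are always independent. We write $Y^{(i)}$ for a sum of $i$ independent copies of $Y$, and $U_V$ for a uniform element of $V$. Finally, set
\[D(X)=\log|G|-H(X)=\E\log p_X(X),\qquad J(W;Y)=D(W)-D(W+Y).\]

\section{Proof overview for Theorem \ref{main}}\label{overview}

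The reduction in this section is that of \cite{NN,HP}. It starts from a weak form of a theorem of Bose and Burton \cite{BB}.

\begin{lemma}\label{avoid}
Let $\dim V>d$, and let $S\subset V\setminus\{0\}$ satisfy $\mu_V(S)\le2^{-d}$. Then some $d$-dimensional subspace of $V$ is disjoint from $S$.
\end{lemma}
\begin{proof}
Put $m=\dim V$. A uniformly random $d$-dimensional subspace contains on average $|S|(2^d-1)/(2^m-1)\le(2^m-2^{m-d})/(2^m-1)<1$ points of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{sumset}]
Suppose there is no blue $2$-dimensional subspace. Then the set $S$ of blue vectors is sum-free, meaning that it is disjoint from $S+S$. If $\mu(S)\le2^{-d}$, apply Lemma \ref{avoid}. Otherwise $\LL(\mu(S))\le d$, so $S+S$ contains a $d$-dimensional subspace once $n\ge c^{-1}d^3(\log2d)^B$. This subspace is red.
\end{proof}

\subsection{Proof of Theorem \ref{sumset}}

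It is enough to cover almost all of a subspace of small codimension. The corresponding lemma in \cite{HP} has codimension $O(\LL(\alpha)^5\LL(\gamma)^2)$.

\begin{lemma}\label{approx}
Let $A\subset G$ have density $\alpha>0$, and let $\gamma\in(0,1)$. There is $V\le G$ with
\[\cdim V\ll\LL(\alpha)^2\log^B(2\LL(\alpha))\,\LL(\gamma)\qquad\text{and}\qquad\mu_V(A+A)\ge1-\gamma.\]
\end{lemma}

We prove this in Section \ref{multisec} (see Remark \ref{onecolor}).

\begin{proof}[Proof of Theorem \ref{sumset} assuming Lemma \ref{approx}]
Let $d$ be the claimed dimension, which we may assume is positive. Apply Lemma \ref{approx} with $\gamma=2^{-d}$. If $c$ is small enough, then $\dim V\ge n/2>d$. Since $0\in A+A$, Lemma \ref{avoid} applies to $V\setminus(A+A)$.
\end{proof}

\subsection{Spread sets expand}

We use a variant of the spreadness condition of \cite{KM}, in which the permitted density increment grows with the codimension.

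\begin{definition}
A nonempty set $A\subset G$ is \emph{$\lambda$-spread} if $\mu_{x+V}(A)\le e^{\lambda\cdim V}\mu(A)$ for all $V\le G$ and $x\in G$.
\end{definition}

\begin{proposition}\label{sse}
There is an absolute constant $c_0>0$ with the following property. Let $k\ge2$ and $0<\theta\le1/4$. Suppose that $A\subset G$ has density at least $e^{-k}$ and is $\lambda$-spread, where $0<\lambda\le c_0\theta/(\log k)^B$. Then, for all nonempty $Y,Z\subset G$,
\[\langle\mu_A,\mu_Y*\mu_Z\rangle\le e^{80}\mu(Y)^{-\theta}\mu(Z)^{-1/4}.\]
\end{proposition}

Here is how this leads to the exponent $3$, ignoring logarithms. To control the $p$-th moment of $\mu_A*\mu_A$ we take $Y$ to be an intersection of up to $p$ translates of $A$, which calls for $\theta\approx1/(kp)$. Any set of density $e^{-k}$ becomes $\lambda$-spread on a coset of codimension at most $k/\lambda\approx k^2p$. In the Ramsey problem, both $k$ and $p$ are of order $d$.

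Proposition \ref{sse} is proved without Croot--Sisask almost-periodicity. We first show that if adding $Y$ to $W$ removes only a small proportion of $D(W)$, then this proportion can be raised to the power $3/2$, up to a constant, while $D(Y)$ grows by a constant factor. After $O(\log\log k)$ rounds it is small enough for Fourier analysis to produce a subspace. This yields an efficient density increment for $Z$ whenever $\|\mu_Y*\mu_Z\|_2$ is a power of $1/\mu(Z)$. Finally, we show that an extremal counterexample $(Y,Z)$ to the proposition has such a large norm, but admits no such increment.

\section{Proof of Proposition \ref{sse}}\label{expansion}

We use three standard facts about entropy.
\begin{itemize}
\item[(E1)] $0\le D(X+Y)\le D(X)\le\log\|p_X\|_\infty$, and $\|p_{X+Y}\|_\infty\le\|p_X\|_\infty$.
\item[(E2)] $J(W+Y';Y)\le J(W;Y)$. This is the inequality of Kaimanovich--Vershik \cite{KV} and Madiman \cite{Mad}.
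\item[(E3)] For probability measures $P,Q$ and $f\ge0$ positive on the support of $P$, Jensen's inequality gives $\KL(P\|Q)\ge\E_P\log f-\log\E_Qf$. In particular, $D(X)\ge\E\log f(X)-\log\E_xf(x)$.
\end{itemize}

\subsection{An entropy inequality and its iteration}

The test function in Lemma \ref{three} and the telescoping sum in Lemma \ref{step} are taken from Polcyn, Reiher and Schoen \cite[Proposition 2.3 and Sections 3--4]{PRS}. They use them once, in the dual group, to bound a Hellinger-type quantity. We instead bound a conditional entropy, so that the output has the same form as the input and the step can be repeated. Conditioning on sums of independent copies, and arguing from an extremal configuration, are in the spirit of Gowers, Green, Manners and Tao \cite{GGMT}.

\begin{lemma}\label{three}
Let $Y_1,Y_2,Y_3$ be independent copies of $Y$. Put $\omega=(Y_1+Y_2,Y_1+Y_3)$, and let $Y^\omega$ have the law of $Y_1$ conditioned on $\omega$. Then $\E_\omega D(Y^\omega)\le3D(Y)$ and, for every $W$,
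\[\E_\omega D(W+Y^\omega)\ge\tfrac32D(W+Y)-\tfrac12D(W+Y^{(3)}).\]
\end{lemma}
\begin{proof}
The first claim holds because $H(Y_1\mid\omega)=3H(Y)-H(\omega)\ge3H(Y)-2\log|G|$.

For the second, we may assume by continuity that $p_W>0$. Let $U=U_G$, and let $P$ and $Q$ be the laws of $(W+Y_i)_{i\le3}$ and $(U+Y_i)_{i\le3}$ on $G^3$. Under both, $(x_1+x_2,x_1+x_3)$ is distributed as $\omega$. Given this pair, $x_1$ is distributed as $W+Y^\omega$ under $P$ and is uniform under $Q$. Hence
\[\KL(P\|Q)=\E_\omega D(W+Y^\omega).\]

Next, for any independent $S$ and $T$, also independent of $U$, we have
\begin{equation}\label{identity}
\E\,\frac{p_{W+S}(U+S)\,p_{W+T}(U+T)}{p_{W+S+T}(U+S+T)}=1.
\end{equation}
Indeed, $U'=U+S+T$ is uniform and independent of $(S,T)$. The numerator equals $p_{W+S}(U'+T)\,p_{W+T}(U'+S)$, whose average over $S$ and $T$ is $p_{W+S+T}(U')^2$.

Let $w_i$ be the density of $W+Y^{(i)}$, and define
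\[f(x_1,x_2,x_3)=\left(\frac{w_1(x_1)w_1(x_2)w_1(x_3)}{w_3(x_1+x_2+x_3)}\right)^{1/2}.\]
Since the characteristic is $2$, at $x_i=U+Y_i$ we have
\[f^2=\frac{w_1(U+Y_1)\,w_1(U+Y_2)}{w_2(U+Y_1+Y_2)}\cdot\frac{w_2(U+Y_1+Y_2)\,w_1(U+Y_3)}{w_3(U+Y_1+Y_2+Y_3)}.\]
Each factor has mean $1$ by \eqref{identity}, so $\E_Qf\le1$ by Cauchy--Schwarz. Under $P$ we have $x_1+x_2+x_3=W+Y_1+Y_2+Y_3$, so $\E_P\log f=\frac32D(W+Y)-\frac12D(W+Y^{(3)})$. Now apply (E3).
\end{proof}

\begin{lemma}\label{step}
For any $W$, $Y$ and integer $j\ge1$, there are an integer $0\le i<j$ and a random variable $Y'$ such that $W'=W+Y^{(i)}$ satisfies
\[D(W')\ge D(W)-(j-1)J(W;Y),\qquad J(W';Y')\le\frac3jJ(W;Y),\qquad D(Y')\le6D(Y).\]
\end{lemma}
\begin{proof}
The numbers $\Delta_i=J(W+Y^{(i)};Y)$ are nonnegative and nonincreasing, by (E1) and (E2). This gives the first inequality for every $i<j$. Also
\[\sum_{i=0}^{j-1}(2\Delta_i-\Delta_{i+1}-\Delta_{i+2})\le2\Delta_0+\Delta_1\le3\Delta_0.\]
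Choose $i$ for which the summand is at most $3\Delta_0/j$. Lemma \ref{three}, applied to $W'$, gives
\[\E_\omega J(W';Y^\omega)\le\tfrac32\Delta_i-\tfrac12(\Delta_i+\Delta_{i+1}+\Delta_{i+2})\le\frac{3\Delta_0}{2j}.\]
A nonnegative random variable exceeds twice its mean with probability less than $1/2$. So some $Y'=Y^\omega$ satisfies both remaining inequalities.
\end{proof}

Once $J(W;Y)$ is very small, we find a subspace by applying Parseval's identity to $\sqrt{p_W}$. This device appears in \cite[Lemma 9]{HKL} and \cite[Lemma 3.1]{PRS}. The codimension is bounded by the entropic proof of Chang's lemma \cite{IMR}.

\begin{lemma}\label{fourier}
Let $k\ge2$. If $\|p_W\|_\infty\le e^k$ and $J(W;Y)\le(10k)^{-2}$, then there is $V\le G$ with $\cdim V\le8D(Y)$ and $D(W+U_V)\ge D(W)-2$.
\end{lemma}
\begin{proof}
Let $V$ be the common kernel of the characters $\chi$ with $|\widehat{p_Y}(\chi)|\ge1/2$. Each of them has $H(\chi(Y))\le\log2-1/8$. Choose $\cdim V$ independent such characters and extend them to a basis of the dual group. Subadditivity of entropy then gives $\cdim V\le8D(Y)$.

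Put $w=p_W$ and $h=\sqrt w$. We use the inequality $\KL(p\|q)\ge\|\sqrt p-\sqrt q\|_2^2$ for densities, and the fact that the mean of a random vector minimizes its expected squared distance to a point. These give
\[J(W;Y)=\E_Y\KL(\tau_Yw\,\|\,p_{W+Y})\ge\E_Y\|\tau_Yh-h*p_Y\|_2^2=\sum_\chi\widehat h(\chi)^2\bigl(1-\widehat{p_Y}(\chi)^2\bigr).\]
The last sum is at least $\frac34\|h-h*\mu_V\|_2^2$. So for $x\in V$, Cauchy--Schwarz gives
\[\|w-\tau_xw\|_1\le2\|h-\tau_xh\|_2\le4\|h-h*\mu_V\|_2\le\frac1{2k}.\]
As $0\le\log(1+w)\le2k$, (E3) with $f=1+w$ yields
\[D(W+U_V)\ge\langle w*\mu_V,\log(1+w)\rangle-\log2\ge\langle w,\log(1+w)\rangle-1-\log2\ge D(W)-2.\qedhere\]
\end{proof}

\begin{lemma}\label{boost}
Let $k\ge2$. If $\|p_W\|_\infty\le e^k$ and $J(W;Y)\le D(W)/81$, then there is $V\le G$ with $\cdim V\ll(\log k)^5D(Y)$ and $D(W+U_V)\ge\frac23D(W)-2$.
\end{lemma}
\begin{proof}
Let $\eps_t=9^{-1-(3/2)^t}$, so that $\eps_0=1/81$ and $\eps_{t+1}=3\eps_t^{3/2}$. Start from $(W_0,Y_0)=(W,Y)$, and obtain $(W_{t+1},Y_{t+1})$ from $(W_t,Y_t)$ by Lemma \ref{step} with $j=\lceil\eps_t^{-1/2}\rceil$. By induction,
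\[J(W_t;Y_t)\le\eps_tD(W),\qquad D(Y_t)\le6^tD(Y),\qquad D(W_{t+1})\ge D(W_t)-\eps_t^{1/2}D(W).\]
Since $(3/2)^t\ge1+t/2$, we have $\sum_t\eps_t^{1/2}\le\frac19\sum_t3^{-t/2}<\frac13$. Thus $D(W_t)\ge\frac23D(W)$ for all $t$.

Stop at the first $t$ with $\eps_tk\le(10k)^{-2}$. Then $(3/2)^t\ll\log k$, and so $6^t\le(3/2)^{5t}\ll(\log k)^5$. The variable $W_t$ is the sum of $W$ and an independent variable. By (E1), Lemma \ref{fourier} applies to $(W_t,Y_t)$, and the resulting subspace satisfies $D(W+U_V)\ge D(W_t+U_V)\ge\frac23D(W)-2$.
\end{proof}

Another use of Lemma \ref{three} weakens the hypothesis on $J$, at polynomial cost.

\begin{lemma}\label{entropic}
Suppose that $\|p_X\|_\infty\le e^k$, that $D(Y)\le K$, and that $D(X+Y)\ge L\ge20$. Then there is $V\le G$ with
\[\cdim V\ll(k/L)^{200}(\log k)^5K\qquad\text{and}\qquad D(X+U_V)\ge L/2.\]
\end{lemma}
\begin{proof}
Note that $k,K\ge L$ by (E1). Put $\eta=1/200$. By compactness, some $G$-valued random variable $T$ maximizes $D(X+T)/(K+D(T))^\eta$. The maximum $M$ is at least $L/(2K)^\eta$. Put $W=X+T$. From $MK^\eta\le D(W)\le k$ and the definition of $M$ we obtain
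\[D(W)\ge0.99L,\qquad D(T)\le(k/M)^{200}\le2(k/L)^{200}K.\]
By Lemma \ref{three}, maximality, and the concavity of $x\mapsto x^\eta$,
\[\tfrac32D(W)-\tfrac12D(X+T^{(3)})\le\E_\omega D(X+T^\omega)\le M(K+3D(T))^\eta\le3^\eta D(W).\]
Therefore
\[J(W;T)\le D(W)-D(X+T^{(3)})\le2(3^\eta-1)D(W)\le D(W)/81.\]
Lemma \ref{boost} gives $V$ of the required codimension with $D(X+U_V)\ge D(W+U_V)\ge0.66L-2\ge L/2$.
\end{proof}

\subsection{A density increment from large energy}

From now on $Y$ and $Z$ denote sets. Write $Y_t=Y\cap(Y+t)$ and $Z_t=Z\cap(Z+t)$. Expanding the definitions gives
\begin{equation}\label{square}
(1_Y*1_Z)^2=\E_t\,1_{Y_t}*1_{Z_t},
\end{equation}
and also
\begin{equation}\label{sizes}
\E_t\mu(Y_t)=\mu(Y)^2,\quad\E_t\mu(Z_t)=\mu(Z)^2,\quad\E_t\mu(Y_t)\mu(Z_t)=\mu(Y)^2\mu(Z)^2\|\mu_Y*\mu_Z\|_2^2.
\end{equation}
Passing to $(Y_t,Z_t)$ is the simplest case of the sifting used in \cite{KM}.

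Call a triple $(V,P,Q)$ \emph{admissible} if $V\le G$ and each of $P,Q$ is a nonempty subset of some coset of $V$. For such a set, write $D_V(P)=\log(|V|/|P|)$.

\begin{lemma}\label{energy}
Suppose that $\mu(Z)\ge e^{-k}$, that $\mu(Y)\ge e^{-K}$, and that $\|\mu_Y*\mu_Z\|_2^2\ge e^L$ with $L\ge80$. Then there is a coset $x+V$ with
\[\cdim V\ll(k/L)^{403}(\log k)^5K\qquad\text{and}\qquad\mu_{x+V}(Z)\ge e^{L/2}\mu(Z).\]
\end{lemma}
\begin{proof}
Put $\phi=\mu_Y*\mu_Z$ and $R=k/L$. Since $\|\phi\|_2^2\le\|\phi\|_\infty\le e^{\min\{k,K\}}$, we have $1\le R\le k$ and $K>0$. Let $M=C_1R^{401}(\log k)^5K$ for a large absolute constant $C_1$. For an admissible triple define, with $\log0=-\infty$,
\[\Theta(V,P,Q)=\E_{x\in P,\,y\in Q}\log\phi(x+y)-\frac{D_V(P)}{16R}-\frac{L\,D_V(Q)}{16K}-\frac{L\cdim V}{256RM}.\]

We first find a triple with $\Theta\ge3L/4$. Choose $(t,y,z)$ uniformly subject to $y\in Y_t$ and $z\in Z_t$. Given $t$, the points $y$ and $z$ are independent and uniform in $Y_t$ and $Z_t$. By \eqref{square}, $y+z$ has density $\phi^2/\|\phi\|_2^2$. Together with \eqref{sizes}, this shows that under this distribution
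\[\E\frac1{\phi(y+z)}\le e^{-L},\qquad\E\frac1{\mu(Z_t)}\le e^{2k},\qquad\E\frac1{\mu(Y_t)}\le e^{2K}.\]
By Jensen's inequality, $\E\,\Theta(G,Z_t,Y_t)\ge L-L/8-L/8$.

Now let $(V,P,Q)$ maximize $\Theta$. Since $\log\phi\le k$, each of the three subtracted terms is at most $k$. That is,
\[D_V(P)\le16Rk,\qquad D_V(Q)\le16RK,\qquad\cdim V\le256R^2M.\]
Let $X$ and $X'$ be uniform on translates of $P$ and $Q$ lying in $V$, and compute $D$ in the group $V$. We claim that $D(X+X')<L/4$.

Suppose not. Apply Lemma \ref{entropic} with parameters $16Rk$, $16RK$ and $L/4$. If $C_1$ is large, it gives $V'\le V$, of codimension at most $M$ in $V$, with $D(X+U_{V'})\ge L/8$. Split $P$ and $Q$ along the cosets of $V'$, and choose parts $P'$ and $Q'$ independently, with probabilities proportional to their sizes. The chain rule gives
\[\E D_{V'}(P')=D_V(P)-D(X+U_{V'}),\qquad\E D_{V'}(Q')\le D_V(Q).\]
The first term of $\Theta$ is unchanged on average. Hence
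\[\E\,\Theta(V',P',Q')\ge\Theta(V,P,Q)+\frac L{128R}-\frac L{256R},\]
contradicting maximality. This proves the claim.

Apply (E3) in the coset $x_0+V$ that contains $P+Q$. It gives
\[\log(\phi*\mu_V)(x_0)\ge\E_{x\in P,\,y\in Q}\log\phi(x+y)-D(X+X')\ge L/2.\]
Since $\phi*\mu_V$ is an average of translates of $\mu_Z*\mu_V$, we have $\|\mu_Z*\mu_V\|_\infty\ge e^{L/2}$, as required.
\end{proof}

\subsection{An extremal pair of sets}

Lemma \ref{energy} is efficient only when $k/L$ is small. We now reduce to a situation in which this ratio is logarithmic.

\begin{proof}[Proof of Proposition \ref{sse}]
Write $\rho(Y,Z)=\E_{y\in Y,\,z\in Z}\mu_A(y+z)$. For $s\in[1/2,1]$, let $\Phi(s)$ be the maximum, over admissible triples $(V,Y,Z)$, of
\[\log\rho(Y,Z)-s\left(\theta D_V(Y)+\tfrac14D_V(Z)\right)-\lambda\cdim V.\]
This is a nonincreasing function of $s$, and it is at most $k$. It suffices to prove $\Phi(1)\le80$, so suppose that $\Phi(1)>80$.

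\medskip
\emph{Step 1: choosing the pair.} Let $N=\lceil\log_2k\rceil$ and $s_i=1-i/(2N)$. As $2^N\Phi(1)>k$, some $0\le i<N$ has $\Phi(s_{i+1})\le2\Phi(s_i)$. Put
\[L=\Phi(s_i)\in(80,k],\qquad u=s_i\theta\in(0,\tfrac14],\qquad v=s_i/4\in[\tfrac18,\tfrac14].\]
Every admissible triple satisfies
\begin{equation}\label{extremal}
\rho(Y',Z')\le\exp\bigl(L+uD_{V'}(Y')+vD_{V'}(Z')+\lambda\cdim V'\bigr).
\end{equation}
Fix $(V,Y,Z)$ attaining equality. Testing $\Phi(s_{i+1})\le2L$ on this triple gives
\begin{equation}\label{smallD}
D_V(Y)\le2NL/\theta,\qquad D_V(Z)\le8NL.
\end{equation}
After translating $A$, $Y$ and $Z$, we may assume that $Y,Z\subset V$. Let $a$ be the restriction of $e^{-\lambda\cdim V}\mu_A$ to $V$. Because $A$ is $\lambda$-spread, the mean of $a$ on $V$ is at most $1$.

For the rest of the proof, densities of subsets of $V$, convolutions and norms are taken in $V$. For $Y',Z'\subset V$ put $\Lambda(Y',Z')=\langle a,1_{Y'}*1_{Z'}\rangle$. Then \eqref{extremal} gives
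\begin{equation}\label{lambda}
\Lambda(Y',Z')\le e^L\mu(Y')^{1-u}\mu(Z')^{1-v},
\end{equation}
with equality for $(Y,Z)$. This also holds if $Y'$ or $Z'$ is empty.

\medskip
\emph{Step 2: the pair has large energy.} By Cauchy--Schwarz, \eqref{square} and \eqref{lambda},
\[\Lambda(Y,Z)^2\le\langle a,(1_Y*1_Z)^2\rangle=\E_t\Lambda(Y_t,Z_t)\le e^L\,\E_t\bigl(\mu(Y_t)\mu(Z_t)\bigr)^{1-u-v}\mu(Y_t)^v\mu(Z_t)^u.\]
By H\"older's inequality and \eqref{sizes}, the right side is at most
\[e^L\mu(Y)^{2(1-u)}\mu(Z)^{2(1-v)}\|\mu_Y*\mu_Z\|_2^{2(1-u-v)}.\]
The left side equals $e^{2L}\mu(Y)^{2(1-u)}\mu(Z)^{2(1-v)}$. Hence $\|\mu_Y*\mu_Z\|_2^2\ge e^L$.

Apply Lemma \ref{energy} in $V$, with the bounds \eqref{smallD}. We obtain $V'\le V$, whose codimension $b$ in $V$ satisfies
\[b\ll N^{404}\log^5(8Nk)\,L/\theta\ll(\log k)^{409}L/\theta,\]
and a coset of $V'$ whose intersection $Z'$ with $Z$ has $D_{V'}(Z')\le D_V(Z)-L/2$. If $c_0$ is small enough, then $\lambda b\le L/32$.

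\medskip
\emph{Step 3: the increment contradicts extremality.} Put $\xi=|Z'|/|Z|$. Applying \eqref{lambda} to $(Y,Z\setminus Z')$, we get
\[\Lambda(Y,Z')\ge\bigl(1-(1-\xi)^{1-v}\bigr)\Lambda(Y,Z)\ge(1-v)\xi\,\Lambda(Y,Z).\]
Therefore $\rho(Y,Z')\ge\frac34\rho(Y,Z)>0$.

For an upper bound, let $Y'$ run over the nonempty intersections of $Y$ with cosets of $V'$. There are at most $|V|/|V'|$ of them, so concavity gives
\[\sum_{Y'}\frac{|Y'|}{|Y|}\left(\frac{|V'|}{|Y'|}\right)^u\le\left(\frac{|V|}{|Y|}\right)^u.\]
Averaging \eqref{extremal} over the triples $(V',Y',Z')$ with weights $|Y'|/|Y|$ now yields
\[\rho(Y,Z')\le e^{\lambda b-vL/2}\rho(Y,Z)\le e^{-L/32}\rho(Y,Z).\]
Since $L>80$, the two bounds are incompatible.
\end{proof}

\section{Proof of Theorem \ref{multi}}\label{multisec}

We first turn expansion into a statement about $A+A$. The sifting identity and the positivity of moments used below are due to Kelley and Meka \cite{KM}.

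\begin{lemma}\label{mixing}
There is an absolute constant $c_1>0$ such that the following holds for all $\alpha,\gamma\in(0,1]$. If $A\subset G$ has density at least $\alpha$ and is $\lambda$-spread, where
\begin{equation}\label{rate}
\lambda=\frac{c_1}{\LL(\alpha)\log^B(2\LL(\alpha))\,\LL(\gamma)},
\end{equation}
then $|\mu_A*\mu_A-1|<1/2$ outside a set of density at most $\gamma$. In particular, $\mu(A+A)\ge1-\gamma$.
\end{lemma}
\begin{proof}
We begin with a cruder claim. Let $k\ge2$ and let $p\ge1$ be an integer. If a set $E$ has density $\beta\ge e^{-k}$ and is $c_0/(2kp\log^Bk)$-spread, then
\begin{equation}\label{crude}
\|\mu_E*\mu_E\|_p\le e^{162}.
\end{equation}

To see this, put $\theta=1/(2kp)$. Given a nonempty set $Y$, write $M=e^{80}\mu(Y)^{-\theta}$. Proposition \ref{sse}, applied to $Z=\{\mu_E*\mu_Y>t\}$, shows that this set has density at most $(M/t)^4$. Integrating, we get $\|\mu_E*\mu_Y\|_2^2\le2M^2$. Thus, for every $Y$,
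\[\|\mu_E*1_Y\|_2^2\le2e^{160}\mu(Y)^{2-2\theta}.\]
Let $F=\mu_E*\mu_E$ and $1\le j<p$, and let $Y$ be the intersection of $j$ independent uniformly random translates of $E$. Then $\E_Y1_Y*1_Y=\beta^{2j}F^j$, and in particular $\E_Y\mu(Y)^2=\beta^{2j}\E F^j$. By Jensen's inequality,
\[\beta^{2j}\E F^{j+1}=\E_Y\|\mu_E*1_Y\|_2^2\le2e^{160}\bigl(\beta^{2j}\E F^j\bigr)^{1-\theta}.\]
Since $\beta^{-2j\theta}\le e$ and $\E F^j\ge1$, we have $\E F^{j+1}\le e^{162}\E F^j$. This proves \eqref{crude}.

We reduce the constant by taking a Cartesian power. A set is $\lambda$-spread exactly when its uniform measure gives mass at most $(e^\lambda/2)^b$ to every affine subspace of codimension $b$. The codimension of an affine subspace of $G_1\times G_2$ is the codimension of its projection to $G_1$ plus that of any nonempty fiber. Hence products of $\lambda$-spread sets are $\lambda$-spread.

Put $i=2\LL(\gamma)$ and $p=8i$. If $c_1$ is small, then \eqref{crude} applies to $E=A^{2000}$ with $k=2000\LL(\alpha)$. It gives
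\[\|\mu_A*\mu_A\|_p\le e^{162/2000}<2^{1/8}.\]
The function $g=\mu_A*\mu_A-1$ has nonnegative Fourier coefficients, so all of its moments are nonnegative. As $i$ is even,
\[2^i\ge\E(1+g)^{8i}\ge\binom{8i}{i}\E g^i\ge8^i\,2^{-i}\,\mu(\{|g|\ge1/2\}).\]
The exceptional set therefore has density at most $2^{-i}\le\gamma$.
\end{proof}

We can now sharpen the sparsity-expansion dichotomy of \cite{HP}, which builds on Chapman and Prendiville \cite{CP}. As in those papers, put $\mu_V^*(A)=\max_x\mu_{x+V}(A)$. By averaging, $\mu^*_{V'}(A)\ge\mu_V^*(A)$ whenever $V'\le V$.

\begin{proposition}\label{dichotomy}
Let $A_1,\dots,A_r\subset G$ and $\alpha,\gamma\in(0,1]$. There is $V\le G$ with
\[\cdim V\ll r\LL(\alpha)^2\log^B(2\LL(\alpha))\,\LL(\gamma)\]
such that every $i$ satisfies $\mu_V^*(A_i)<\alpha$ or $\mu_V(A_i+A_i)\ge1-\gamma$.
\end{proposition}
\begin{proof}
With $\lambda$ as in \eqref{rate}, choose $V$ to maximize
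\[\sum_{i=1}^r\log\max\{\alpha,\mu_V^*(A_i)\}-\lambda\cdim V.\]
Comparison with $G$ gives $\cdim V\le r\log(1/\alpha)/\lambda$, which implies the stated bound.

Suppose that $\mu_V^*(A_i)\ge\alpha$, and choose $x$ so that $A'=(A_i+x)\cap V$ has density $\mu_V^*(A_i)$ in $V$. Let $V'\le V$ have codimension $b$ in $V$. No term of the sum decreases on passing to $V'$, so maximality gives $\mu_{V'}^*(A_i)\le e^{\lambda b}\mu_V^*(A_i)$. Thus $A'$ is $\lambda$-spread in $V$. Since $A'+A'\subset A_i+A_i$, Lemma \ref{mixing} completes the proof.
\end{proof}

\begin{remark}\label{onecolor}
The case $r=1$ gives Lemma \ref{approx}, because $\mu_V^*(A)\ge\mu(A)$ for every $V$. This completes the proofs of Theorems \ref{main} and \ref{sumset}.
\end{remark}

\subsection{Proof of Theorem \ref{multi} given Proposition \ref{dichotomy}}

Suppose that none of the first $r-1$ colors contains a $2$-dimensional subspace, so that the color classes $A_1,\dots,A_{r-1}$ are sum-free. Apply Proposition \ref{dichotomy} to them with $\alpha=\gamma=2^{-\ell}$. The resulting subspace $V$ has codimension $O(r\ell^3(\log2\ell)^B)$. So $\dim V>d$ once $n$ is a large enough multiple of $r\ell^3(\log2\ell)^B$.

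Since $A_i$ is disjoint from $A_i+A_i$, both alternatives in the proposition give $\mu_V(A_i)\le2^{-\ell}$. The union of the $A_i$ therefore has density at most $r2^{-\ell}\le2^{-d}$ in $V$, and it does not contain $0$. Lemma \ref{avoid} provides a $d$-dimensional subspace in the last color. \qed

\section{Another application}\label{another}

Write $mA$ for the $m$-fold sumset of a set $A\subset G$ of density $\alpha$. The polynomial Bogolyubov conjecture asks for a subspace of codimension $O(\LL(\alpha))$ in $mA$, for some absolute constant $m$. Sanders \cite{SanBR} obtained $O(\LL(\alpha)^4)$ for $4A$, which Fei \cite{Fei} and Hosseini, Kelley and Lovett \cite{HKL} recently improved to $O(\LL(\alpha)^3)$. Codimension $O(\LL(\alpha)^2)$ is known for $8A$ \cite{HKL} and, by a different argument, for $12A$ \cite{PRS}. Up to powers of $\log\LL(\alpha)$, the next theorem gives the exponent $2$ for $4A$, the exponent $4/3$ for $8A$, and exponents tending to $1$ for longer sums.

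\begin{theorem}\label{bogo}
For every $j\ge1$ there is a constant $C_j$ such that, if $A\subset G$ has density at least $\alpha>0$, then $2^{j+1}A$ contains a subspace of codimension at most
\[C_j\,\LL(\alpha)^{\kappa_j}\log^B(2\LL(\alpha)),\qquad\text{where }\kappa_j=\frac{2^j}{2^j-1}.\]
\end{theorem}
\begin{proof}
For $j=1$, Lemma \ref{approx} gives $V$ of the required codimension with $\mu_V(A+A)\ge3/4$. Then $V\subset4A$ by the pigeonhole principle.

Let $j\ge2$. Put $k=2\LL(\alpha)$, $k'=k^{2-\kappa_j}$, $\theta=k'/(4k)$ and $\lambda=c_0\theta/\log^Bk$. Choose a coset $x+V$ maximizing $e^{-\lambda\cdim V}\mu_{x+V}(A)$. Then
\[\cdim V\le k/\lambda\ll k^{\kappa_j}\log^Bk,\]
and $A'=(A+x)\cap V$ is $\lambda$-spread in $V$, with density at least $\alpha$. Apply Proposition \ref{sse} in $V$ to $A'$, with $Y=A'$ and $Z=A'+A'$. The inner product equals $1/\mu_V(Z)$, so
\[\tfrac34\log(1/\mu_V(Z))\le80+k'/4.\]
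Thus $Z\subset A+A$ has density $e^{-O(k')}$ in $V$. Since $(2-\kappa_j)\kappa_{j-1}=\kappa_j$, the case $j-1$, applied to $Z$ in $V$, finishes the proof.
\end{proof}

\section{Concluding remarks and open problems}

The conjecture of \cite{HP} that $R_{\F_2}(2,d)=\Theta(d)$ remains open. One way to improve Theorem \ref{main} further would be to weaken the spreadness required in Lemma \ref{mixing}. When $\alpha=\gamma=2^{-d}$ we need $\lambda=d^{-2-o(1)}$. If $\lambda=c/d$ were enough, the proof of Proposition \ref{dichotomy} would give $R_{\F_2}(2,d)=O(d^2)$. The Ramsey problem also needs less than the lemma provides, since it uses only that $\mu_A*\mu_A$ is usually positive.

The logarithmic factors come from two places: the number of rounds in Lemma \ref{boost}, and the choice of $s_i$ in the proof of Proposition \ref{sse}. Does that proposition hold with $\lambda=c\theta$, regardless of the density of $A$? A positive answer would give $R_{\F_2}(2,d)=O(d^3)$.

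\end{document}
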